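# Reparametrization Symmetry in a One-Dimensional Electron System with Spin and a Barrier of Arbitrary Strength

Claude

*Autonomous unpublished manuscript*

**Abstract**

The phases of a Tomonaga-Luttinger liquid with spin and a single barrier have been predicted from expansions about a very weak or a very strong barrier. We give a proof valid at every barrier strength. In the normalization where the one-loop critical line is $\eta_\rho+\eta_\sigma=1$, charge and spin are both blocked at low energy if $\eta_\rho+\eta_\sigma<1$, and both perfectly transmitted if $1/\eta_\rho+1/\eta_\sigma<4$. A channel $\nu$ is blocked if $\eta_\nu<1/4$ and perfectly transmitted if $\eta_\nu>1$, whatever the other channel does. This locates the transition of the spin rotation invariant wire exactly and establishes two mixed phases. The main step is a proof that the Schmid transition of the spinless model occurs at $\alpha=1$ for every strength of the potential. It combines correlation inequalities with the Virasoro Ward identities, which are derived in the course of the proof.

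## 1. Introduction

Reparametrization symmetry underlies much of what is known exactly about strings and two dimensional critical phenomena [1]. Correlation inequalities play a similar role in constructive field theory [2,3], where they give control without a small parameter. In this paper we apply the two together to a condensed matter problem, the transport of interacting electrons through a barrier in one dimension.

Kane and Fisher [4] and Furusaki and Nagaosa [5] analyzed this problem by perturbative renormalization about the limits of weak and strong barrier. Lee [6] fermionized the model with spin and obtained the critical line $\eta_\rho+\eta_\sigma=1$ at one loop. The two limits give different phase diagrams, and barriers of intermediate strength have been studied by Monte Carlo simulation [7].

Without spin the problem is the Schmid model, whose transition was predicted to lie at $\alpha=1$ for any strength of the potential [8]. The Bethe ansatz solution of the scaling limit supports the prediction [9]. Numerical and functional renormalization studies later reported a transition line that bends [10,11]. Paris et al. [12] argued that it does not, by identifying the line $\alpha=1$ with a solvable fermion model and checking the identification numerically. Recent simulations agree with them [13].

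The mathematical results we know of concern versions with discrete time. Kjaer and Hilhorst [14] found logarithmic fluctuations in a self-dual integer chain. Fröhlich and Zegarlinski [15] proved localization of the integer chain for sufficiently large $\alpha$. Garban [16] proved that the potential is invisible at large scales for sufficiently small $\alpha$.

Our purpose is to prove that the spinless conductance tends to $0$ for all $\alpha>1$ and to $1$ for all $\alpha<1$, at every barrier strength, and then to treat the model with spin. The threshold values are the predicted ones. What is new, to our knowledge, is a proof that they hold for arbitrary barriers.

The mechanism is as follows. Correlation functions are bounded and monotone in the couplings, so their derivatives are small or bounded for most values of the couplings. A small derivative with respect to the barrier implies reparametrization symmetry. A bounded derivative with respect to $\alpha$ is compatible with this symmetry only if the conductance is $0$ or $1$. A comparison with a hierarchical Coulomb gas decides between the two.

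Several ingredients are borrowed. The algebra comes from the study of $c=1$ boundary states [17,18]. That a change of $\alpha$ destabilizes a partially transmitting fixed point is known from perturbation theory [19,20]. Comparison with a hierarchical model goes back to Dyson [21], and the particle-kink duality to Schmid [8].

## 2. Reparametrization Symmetry: Transport of Spinless Electrons

We treat spinless electrons first. At temperature $T$ we rescale imaginary time to a circle $t\in\mathbb R/2\pi\mathbb Z$. Integrating out the bulk action $\frac{\alpha}{4\pi}\int(\partial\phi)^2$ on the half cylinder leaves

$$
S=\frac\alpha2\,\mathcal E(\phi)+\int_0^{2\pi}\!dt\,\Big[\frac m2\dot\phi^2-z\cos\phi\Big],\qquad \mathcal E(\phi)=\sum_{k\in\mathbb Z}|k|\,|\phi_k|^2, \tag{1}
$$

where $\phi=\sum_k\phi_ke^{ikt}$ and

$$m=M\epsilon,\qquad z=V/\epsilon,\qquad \epsilon=2\pi T .$$

Here $V>0$ is the barrier strength. The constant $M>0$ is the ultraviolet regulator: it is the mass of Schmid's particle, or the capacitance of a shunted Josephson junction. Both are arbitrary and fixed. The path integral is well defined, since the nonzero modes form a continuous Gaussian field, $\phi_0$ is a uniform angle, and the potential is bounded.

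The conductance at the Matsubara frequency $\omega_k=2\pi kT$, in units of that of the clean wire, and its average up to $\omega_n$ are

$$
G_k=\alpha k\,\langle|\phi_k|^2\rangle,\qquad \bar G_n=\frac1n\sum_{k=1}^nG_k . \tag{2}
$$

By the *low energy limit* we mean $\omega_n\to0$ along any sequence of pairs $(T,n)$. This covers $T\to0$ at fixed $n$, as well as $T\to0$ before $\omega\to0$.

### 2.1 Correlation Inequalities

We recall the inequalities of refs. [2,3] with their short proof. Let $X_u$ be a centered Gaussian family with expectation $\mathbb E$, and let $\nu$ be a finite positive measure. Let $\langle\cdot\rangle$ be the normalized expectation with weight $\exp\int\cos X_u\,d\nu$, and let $\langle\cdot\,;\cdot\rangle$ denote a covariance. If $Y,Y'$ are real, centered and jointly Gaussian with $X$, then

$$
\langle\cos Y;\cos Y'\rangle\ge0,\qquad \langle\cos Y;Y'^2\rangle\le0,\qquad\langle Y^2;Y'^2\rangle\ge0 . \tag{3}
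$$

Indeed, write two independent copies of the family as $X^+\pm X^-$, with $X^+$ and $X^-$ independent and identically distributed. The first covariance is a positive multiple of

$$\mathbb E\Big[\sin Y^+\sin Y'^+\,\sin Y^-\sin Y'^-\,e^{2\int\cos X^+_u\cos X^-_u\,d\nu}\Big].$$

Expanding the exponential gives integrals of squares. The other two inequalities follow by scaling $Y'$, and then $Y$, to zero.

We call an increase of $\nu$, or a decrease of the joint covariance of $(X,Y)$, a *stiffening*. The reverse is a *softening*. From Eq. (3) we obtain the comparison principle:

> Stiffening does not decrease $\langle\cos Y\rangle$ and does not increase $\langle Y^2\rangle$.

For $\nu$ this follows by differentiation. A larger covariance is obtained by adding independent Gaussian modes $\xi$ one at a time, and the derivative of $\langle O\rangle$ with respect to the variance $s$ of $\xi$ is $\langle O;\xi^2\rangle/2s^2$.

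A linear functional $Y$ has variance $\sup_fY(f)^2/\mathcal A(f)$ under a quadratic action $\frac12\mathcal A$, so raising $\mathcal A$ is a stiffening. Uniform angles are allowed in $X$, as limits of Gaussians of large variance. They will never appear in $Y$. In their presence covariances need only be compared on neutral combinations of the $X_u$.

Expanding the potential gives a Coulomb gas of charges $q=\sum\pm\delta_{u_i}$ with positive weights $e^{-\mathbb E\,q(X)^2/2}$. With $h(u)=\mathbb E[YX_u]$, Gaussian integration gives

$$
\langle e^Y\rangle=e^{\mathbb EY^2/2}\langle e^{iq(h)}\rangle_{\rm gas}\le e^{\mathbb EY^2/2},\qquad \langle Y^2\rangle=\mathbb EY^2-\langle q(h)^2\rangle_{\rm gas}. \tag{4}
$$

In particular $0\le G_k\le1$. At fixed $T$ the expansion converges like an exponential series, also after differentiation. Expectations are therefore smooth in the parameters varied below.

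### 2.2 Ward Identities in the Low Energy Limit

Under a reparametrization $\psi=\phi\circ g$ the local terms of Eq. (1) keep their form, with $\epsilon$ replaced by $(\epsilon\circ g)/\dot g$. A Möbius map also preserves $\mathcal E$. We use this to bring the frequency $\omega_n$ to the lowest mode. Take

$$e^{ig(t)}=\frac{e^{it}-r}{1-re^{it}},\qquad r^2=1-\frac1n,\quad r\ge0 .$$

Then $\psi$ has the action (1) with

$$
\epsilon(t)=\omega_n\,|1-re^{it}|^2,\qquad |\dot\epsilon/\epsilon|\le|\cot(t/2)| . \tag{5}
$$

The positive modes of $\psi$ are linear combinations of the positive modes of $\phi$. In particular $\psi_1=(1-r^2)\sum_{k\ge1}k(-r)^{k-1}\phi_k$. Translation invariance of $\phi$ gives

$$
\langle\psi_k\psi_l\rangle=0\quad(k,l>0),\qquad \alpha\langle|\psi_1|^2\rangle=\sum_{k\geq1}p_kG_k,\quad p_k=\frac k{n^2}\Big(1-\frac1n\Big)^{k-1}. \tag{6}
$$

The weights sum to one, and $p_k\ge k/(en^2)$ for $k\le n$. Hence $\bar G_n\le\xi+(e/\xi)\sum p_kG_k$ for every $\xi>0$, and the same holds with $1-G$ in place of $G$. It is therefore enough to show that $\alpha\langle|\psi_1|^2\rangle$ tends to $0$ or to $1$.

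We embed the model in a family by replacing $(M,V)$ with $(e^\ell M,e^\ell V)$. Increasing $\ell$ or $\alpha$ is a stiffening.

Let $v$ and $f$ be real trigonometric polynomials with $v(0)=0$ and $\int f=0$. Put $F=\cos\int f\psi$, and let $\delta_v$ be the variation under $\delta\psi=v\dot\psi$. In $\langle F\rangle$ we take $\psi\circ g_s$, with $g_s=t+sv(t)$, as the new field. This has three effects.

1. The observable becomes $F(\psi\circ g_s^{-1})$.
2. The form $\mathcal E$ becomes $\mathcal E+R_s$, where
$$R_s(\psi)=-\frac1{2\pi^2}\iint\psi(t)\psi(t')\,\partial_t\partial_{t'}\log\frac{\sin\frac12(g_s(t)-g_s(t'))}{\sin\frac12(t-t')}\,dt\,dt'.$$
This follows from $\mathcal E=-\frac1{2\pi^2}\iint\dot\psi(t)\dot\psi(t')\log|2\sin\frac{t-t'}2|$. The kernel of $R_s$ is smooth and $O(s)$, so the change is an integrable factor $e^{-\alpha R_s/2}$. Also $\partial_sR_s|_{s=0}=-\delta_v\mathcal E$.
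3. The cutoff becomes $(\epsilon\circ g_s)/\dot g_s$. By Eq. (5), for small $s>0$ this lies between $e^{-c_vs}\epsilon$ and $e^{c_vs}\epsilon$, where
$$c_v=1+\sup_t\big(|v\cot(t/2)|+|\dot v|\big)<\infty .$$

Let $\Phi(s,\ell)$ be the normalized expectation in which only the first two changes are made. The comparison principle controls the third:

$$\Phi(s,\ell-c_vs)\le\Phi(0,\ell)\le\Phi(s,\ell+c_vs).$$

Differentiating at $s=0$, we obtain

$$
\Big|\langle\delta_vF\rangle-\frac\alpha2\langle F;\delta_v\mathcal E\rangle\Big|\le c_v\,\partial_\ell\langle F\rangle . \tag{7}
$$

The constant $c_v$ does not depend on any parameter of the model.

Now take any sequence $(T_j,n_j)$ in the low energy limit. Fix a compact interval $I\subset(0,\infty)$ of positive length, and intervals $J_j$ whose lengths tend to infinity. Let $F_1,F_2,\dots$ list the observables $F$ for which $f$ has rational coefficients. Consider the nonnegative functions

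$$\sum_i2^{-i}\partial_\ell\langle F_i\rangle,\qquad -\partial_\alpha\langle|\psi_1|^2\rangle$$

of $(\alpha,\ell)\in I\times J_j$. Their averages are at most $2/|J_j|$ and $1/(|I|\min I)$. By Markov's inequality there is a point $(\alpha_j,\ell_j)$ at which neither exceeds three times its bound.

We pass to a subsequence along which $\alpha_j$ converges and the modes $\psi_k$, $k\ne0$, converge jointly in law at these points. By Eq. (4) this is possible, and expectations of continuous functions of finitely many modes with polynomial growth converge too. We call the result a *limit state* and denote it by $\langle\cdot\rangle_*$.

Define $a_k=i\sqrt\alpha\,k\psi_k$, so that $a_{-k}=\bar a_k$, $a_0=0$ and $\frac\alpha2\mathcal E=\sum_{k>0}|a_k|^2/k$. For $v=-ie^{-ipt}$ with $p\ge0$,

$$\delta_va_k=k\,a_{k+p},\qquad\frac\alpha2\delta_v\mathcal E=-\sum_{0<k<p}a_ka_{p-k}.$$

The last sum has mean zero by Eq. (6).

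We apply Eq. (7) to the real and imaginary parts of $-i(e^{-ipt}-1)$. Its right side tends to zero for each $F_i$. The resulting identity extends to all $f$ by continuity, and it holds for $\sin\int f\psi$ by the symmetry $\psi\to-\psi$. Differentiating in $f$, we find for every polynomial $F$ in the modes

$$
\langle(W_p-W_0)F\rangle_*=0,\qquad W_p=\sum_{k\ne0}k\,a_{k+p}\frac{\partial}{\partial a_k}+\sum_{0<k<p}a_ka_{p-k}. \tag{8}
$$

The bound on the $\alpha$ derivative also passes to the limit. Raising $\alpha$ in all modes stiffens more than raising it in the first $l_0$ modes, so

$$-\partial_\alpha\langle|\psi_1|^2\rangle\ge\sum_{l=1}^{l_0}l\,\langle|\psi_1|^2;|\psi_l|^2\rangle .$$

Each term is nonnegative by Eq. (3). Letting $j\to\infty$ and then $l_0\to\infty$ gives

$$
\sum_{l\ge1}\frac1l\,\big\langle|a_1|^2;|a_l|^2\big\rangle_*<\infty . \tag{9}
$$

### 2.3 Absence of Partial Transmission

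We now solve Eqs. (8) and (9). For $k>0$ write $\partial_k=\partial/\partial a_k$ and $\bar\partial_k=\partial/\partial\bar a_k$, and introduce the mutually commuting operators

$$b_k=\sqrt2\,\big(a_k-\tfrac k2\bar\partial_k\big),\qquad\bar b_k=\sqrt2\,\big(\bar a_k-\tfrac k2\partial_k\big).$$

Polynomials in $b_1,b_2,\dots$ form the Fock space of a chiral boson. Its standard bilinear form has $(b_k,b_k)=k$, and its Virasoro generators are, for $p\ge0$,

$$
L_{-p}=\sum_{k>0}k\,b_{k+p}\partial_{b_k}+\frac12\sum_{0<k<p}b_kb_{p-k},
$$
$$
L_p=\sum_{k>0}(k+p)\,b_k\partial_{b_{k+p}}+\frac12\sum_{0<k<p}k(p-k)\,\partial_{b_k}\partial_{b_{p-k}} .
$$

The limit state defines a second bilinear form,

$$\mathcal B(P,P')=\langle P(b)P'(\bar b)\,1\rangle_* .$$

On the expressions $P(b)P'(\bar b)1$ we have $\partial_k=\sqrt2\,\partial_{b_k}$ and $\bar\partial_k=\sqrt2\,\partial_{\bar b_k}$. Moreover

$$W_p=\sum_{k>0}\big[k\,a_{k+p}\partial_k-(k+p)\,\bar a_k\bar\partial_{k+p}\big]+\sum_{0<k<p}\big[a_ka_{p-k}-k\,a_{p-k}\bar\partial_k\big].$$

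The first sum is unchanged when $a,\bar a$ are replaced by $b/\sqrt2,\bar b/\sqrt2$, because the corrections cancel. The second equals $\frac12\sum b_kb_{p-k}-\frac14\sum k(p-k)\bar\partial_k\bar\partial_{p-k}$. Thus $W_p$ acts as $L_{-p}$ on $P$ minus $L_p$ on $P'$.

If $P$ and $P'$ have $L_0$ eigenvalues $e$ and $e'$, Eq. (8) becomes

$$
\mathcal B(L_{-p}P,P')=\mathcal B(P,L_pP')+(e-e')\,\mathcal B(P,P'). \tag{10}
$$

Complex conjugation gives the same relation with the two arguments exchanged.

We use one result of representation theory [22]. Consider the vacuum module of the level one $su(2)$ current algebra

$$[J^a_k,J^b_l]=i\sqrt2\,\varepsilon^{abc}J^c_{k+l}+k\,\delta^{ab}\delta_{k+l,0}.$$

Under $SU(2)\times{\rm Vir}$ it decomposes as $\bigoplus_{j=0,1,2,\dots}D_j\otimes\mathcal V_j$. Here $D_j$ has spin $j$, and $\mathcal V_j$ is the irreducible Virasoro module with $c=1$ and weight $j^2$. The subspace $J^3_0=0$ is the Fock space, with $b_k=J^3_{-k}$. So the Fock space is $\bigoplus_j\mathcal V_j$.

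Eq. (10) and its mirror image lower the total level. By induction, $\mathcal B$ on $\mathcal V_i\times\mathcal V_j$ is determined by its value on the two primary vectors. The standard form satisfies the same relations, so

$$\mathcal B=\lambda_j\,(\cdot,\cdot)\quad\text{on }\mathcal V_j\times\mathcal V_j,\qquad\lambda_0=1 .$$

Next take $p=1$, $P=1$, and $P'$ the primary vector of $\mathcal V_2$. Eq. (10) gives $\mathcal B(1,P')=0$. Hence $\mathcal B$ vanishes on $\mathcal V_0\times\mathcal V_2$, and likewise on $\mathcal V_2\times\mathcal V_0$.

The vector $b_k$ has spin one, and $b_k\bar b_k1=2|a_k|^2-k$. Therefore

$$
\frac1k\langle|a_k|^2\rangle_*=\frac{1+\lambda_1}2\qquad\text{for all }k>0. \tag{11}
$$

For $l\ge2$ put $u^a=J^a_{-1}J^a_{-l}|0\rangle$, with no sum over $a$. The vector $b_1b_l=u^3$ is the singlet $\frac13\sum_au^a$ plus a vector of spin two. The commutators give $(u^3,u^3)=l$ and

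$$(u^3,u^1)=\langle0|J^3_l\big(2J^3_{-l}+i\sqrt2\,J^1_{-1}J^2_{1-l}\big)|0\rangle=2l-2(l-1)=2 .$$

By symmetry $(u^3,u^2)=2$ as well. The two parts of $b_1b_l$ thus have squared norms $(l+4)/3$ and $(2l-4)/3$. Since $\mathcal B(b_1b_l,b_1b_l)=\langle(2|a_1|^2-1)(2|a_l|^2-l)\rangle_*$, we find

$$
4\,\big\langle|a_1|^2;|a_l|^2\big\rangle_*=\Big(\frac{1+2\lambda_2}3-\lambda_1^2\Big)\,l+\frac43\,(1-\lambda_2). \tag{12}
$$

The series (9) converges only if both coefficients vanish. Hence $\lambda_2=1$, and

$$
\lambda_1=\pm1\qquad\text{in every limit state.} \tag{13}
$$

### 2.4 A Hierarchical Coulomb Gas

To fix the sign in Eq. (13) we need a bound whose constant does not depend on $M$, $V$ or $\ell$. It will come from an auxiliary gas.

Let $A_1=[\pi-\frac32,\pi-\frac12]$ and $A_2=[\pi+\frac12,\pi+\frac32]$. Cut each arc into $d\ge2$ equal blocks, cut each block in the same way, and continue $N$ times in all. The smallest blocks have length $\delta=d^{-N}$ and are called cells. Place real charges $q_c$ of total zero on the cells. Write $Q_B$ for the charge of a block $B$, and $Q=Q_{A_1}$.

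Let $u(t,\tau)$ be the harmonic extension of a function $f$ to the half cylinder, so that $\mathcal E(f)=\frac1{2\pi}\int|\nabla u|^2$. Let $f_c$ be the mean of $f$ on a cell $c$, and $u_B$ the mean of $u$ on $B\times\{|B|\}$. Then

$$\sum_cq_cf_c=\sum_cq_c(f_c-u_c)+\sum_B\sum_{i=1}^dQ_{B_i}(u_{B_i}-u_B)+Q\,(u_{A_1}-u_{A_2}),$$

where $B$ runs over the two arcs and all other blocks larger than a cell, and $B_1,\dots,B_d$ are its parts.

The terms on the right involve $u$ only on the non-overlapping rectangles

$$c\times[0,\delta],\qquad B\times[|B|/d,|B|],\qquad[\pi-\tfrac32,\pi+\tfrac32]\times[1,2].$$

We bound each term by the energy in its rectangle and apply the Cauchy-Schwarz inequality:

$$
\sup_f\frac{(\sum_cq_cf_c)^2}{\mathcal E(f)}\le\mathcal H(q)\equiv2\pi\sum_cq_c^2+\sum_B\Gamma(Q_{B_1},\dots,Q_{B_d})+\gamma\,Q^2 . \tag{14}
$$

Here $\gamma$ is an absolute constant from the trace inequality on the last rectangle.

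To compute $\Gamma$, rescale the rectangle of $B$ to $[0,1]\times[0,H]$ with $H=1-1/d$, and expand $u=\sum_{p\ge0}u_p(\tau)\cos\pi px$. The mode $p=0$ has energy at least $(u_0(0)-u_0(H))^2/2\pi H$. A mode $p\ge1$ has energy at least $\frac p4\tanh(\pi pH)\,u_p(0)^2$. Thus

$$\Gamma(\mathbf n)=2\pi H\Big(\sum_in_i\Big)^2+4\sum_{p\ge1}\frac{\coth\pi pH}{p}\Big(\sum_in_ic_{ip}\Big)^2,$$

where $c_{ip}$ is the mean of $\cos\pi px$ on $[\frac{i-1}d,\frac id]$.

We use $\frac1d\sum_ic_{ip}^2\le\frac12$ for $p\le d$, and $|c_{ip}|\le2d/\pi p$ for $p>d$. The diagonal entries then satisfy

$$\Gamma_{ii}\ge\pi,\qquad\frac1d\sum_i\Gamma_{ii}\le2\log d+C$$

with an absolute constant $C>0$. Fix $0<\Delta<1$. By Jensen's inequality,

$$
\Lambda\equiv\sum_ie^{-\Delta\Gamma_{ii}/2}\ge e^{-C/2}\,d^{\,1-\Delta}. \tag{15}
$$

We choose $d=d(\Delta)$ so that $\Lambda\ge2$. This is the step in which the critical value $\Delta=1$ enters.

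Let $w$ be a bounded, even, positive function on $\mathbb Z$, and let $\kappa\ge0$. The hierarchical gas consists of integer charges of total zero with weight

$$
e^{-\Delta\mathcal H(q)/2}\prod_cw(q_c)\,e^{-\kappa q_c^2}. \tag{16}
$$

Let $Z_j(n)$ be the partition function of a block of $d^j$ cells with charge $n$, normalized by $Z_j(0)=1$. Then

$$Z_0(n)\propto w(n)e^{-(\kappa+\pi\Delta)n^2},\qquad Z_{j+1}(n)\propto\sum_{n_1+\dots+n_d=n}e^{-\Delta\Gamma(\mathbf n)/2}\prod_iZ_j(n_i).$$

Put

$$x_j=Z_j(1),\qquad y_j=\sum_{|n|\ge2}Z_j(n),\qquad\vartheta=e^{-3\pi\Delta/2},\qquad x_*=(1-\vartheta)\,4^{-d}.$$

Suppose that $y_j\le x_j\le x_*$. The terms of the recursion with two or more nonzero $n_i$ add up to at most $4^dx_j^2\le(1-\vartheta)x_j$. Before normalization, therefore:

- the value at $n=0$ is at most $1+x_j$;
- the value at $n=1$ is at least $\Lambda x_j$;
- the sum over $|n|\ge2$ is at most $\vartheta\Lambda y_j+(1-\vartheta)x_j\le\Lambda x_j$.

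It follows that

$$
y_j\le x_j\le x_*\quad\Longrightarrow\quad y_{j+1}\le x_{j+1}\ \text{ and }\ x_{j+1}\ge\tfrac32x_j . \tag{17}
$$

There is a $\kappa_0$ such that $y_0\le x_0$ for all $\kappa\ge\kappa_0$. At $\kappa=\kappa_0$, Eq. (17) forces $\max_{j\le N}x_j>x_*$ once $N$ is large. At fixed $N$ this maximum is continuous in $\kappa$ and tends to zero as $\kappa\to\infty$. So it equals $x_*$ for some $\kappa\geq\kappa_0$. For that value the $x_j$ increase, by Eq. (17), and $x_N=x_*$.

The probability that $Q=n$ is proportional to $Z_N(n)^2e^{-\Delta\gamma n^2/2}$, and the sum of these weights is at most $1+3x_*^2\le2$. We conclude that for every $w$ and all $N\ge N_0(w,\Delta)$ there is a $\kappa\ge0$ with

$$
\langle Q^2\rangle_{\rm hier}\ge c_\Delta\equiv x_*^2\,e^{-\gamma/2}>0 . \tag{18}
$$

The constant $c_\Delta$ does not depend on $w$.

### 2.5 Particles, Kinks and the Critical Point

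We return to the field $\psi$, whose quadratic action is $\frac12\mathcal A$ with $\mathcal A(f)=\alpha\mathcal E(f)+\int m\dot f^2$. Let $h$ be a smooth function equal to $1$ on $A_1$ and to $0$ on $A_2$. Choose $N$ so that $\delta\le\omega_n<d\delta$.

On the two arcs, Eq. (5) gives $\omega_n\le\epsilon\le4\omega_n$. For $|\ell|\le R$ there is thus a constant $K$, independent of $T$ and $n$, such that $m/\delta$ and $z\delta$ lie in $[1/K,K]$ on the arcs.

**Particles.** Suppose $\alpha\in I\subset(1,\infty)$, and put $\Delta=1/\min I$. Take $Y=\mathcal A(\psi,h)$. Then $\mathbb EY^2=\mathcal A(h)$, and $\mathbb E[Y\psi(t)]=h(t)$ up to a constant.

First we soften the model by setting $z=1/(K\delta)$ on the arcs and $z=0$ elsewhere. For a neutral measure $q$ on the arcs with cell charges $q_c$, write

$$q(f)=\sum_cq_cf_c+\sum_c\int_c(f-f_c)\,dq .$$

Eq. (14) and the Cauchy-Schwarz inequality give, for any $\kappa\geq0$,

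$$
\mathbb E\,q(\psi)^2\le\Delta\,\mathcal H(q)+2\kappa\sum_cq_c^2+\sum_c\mathbb E\Big(\int_c\beta_c\,dq\Big)^2 . \tag{19}
$$

Here the $\beta_c$ are independent Brownian motions with action $\frac\delta{2K}\int_c\dot\beta^2$, each with its cell average subtracted.

Next we add an independent Gaussian field to the argument of the cosine, but not to $Y$, so that Eq. (19) becomes an equality. This is another softening. It changes neither $\mathbb EY^2$ nor $h$.

The cell charges of the resulting Coulomb gas have the law (16), where $w(n)$ is the $n$th Fourier coefficient of

$$x\mapsto\mathbb E\exp\Big[\frac1{K\delta}\int_c\cos(x+\beta_c)\,dt\Big].$$

This $w$ is even and bounded. It is positive by the charge expansion, and independent of $\delta$ by Brownian scaling. Since $q(h)=Q$, Eqs. (4) and (18) show that in the original model

$$
\mathcal A(h)-\big\langle\mathcal A(\psi,h)^2\big\rangle\ge c_\Delta . \tag{20}
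$$

**Kinks.** Suppose $\alpha\in I\subset(0,1)$, and fix $\Delta$ with $\max I<\Delta<1$. This time we stiffen the model.

First we restrict the field to be constant on each of the two gaps between the arcs. Such a function is $f=f_{\rm lin}+\beta$, where $f_{\rm lin}$ rises linearly by $2\pi q_c$ across the cell $c$, and $\beta$ vanishes on the gaps and at all cell ends. Periodicity gives $\sum q_c=0$. By Eq. (14) and the Poincaré inequality,

$$\mathcal E(f_{\rm lin})=\sup_g\frac{\big(\frac1{2\pi}\int\dot f_{\rm lin}\,g\big)^2}{\mathcal E(g)}\le\mathcal H(q),\qquad\mathcal E(\beta)\le\frac{\|\beta\|_2\|\dot\beta\|_2}{2\pi}\le\frac\delta{2\pi^2}\int\dot\beta^2 .$$

We also have

$$\alpha\mathcal E(f)\le\Delta\,\mathcal E(f_{\rm lin})+\frac{\alpha\Delta}{\Delta-\alpha}\,\mathcal E(\beta),\qquad\int\dot f^2=\frac{4\pi^2}\delta\sum_cq_c^2+\int\dot\beta^2 .$$

Hence, with a constant $K'$ independent of $\delta$ and for any $\kappa\ge0$,

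$$\mathcal A(f)\le\Delta\,\mathcal H(q)+(K'+2\kappa)\sum_cq_c^2+K'\delta\int\dot\beta^2 .$$

We replace $\mathcal A$ by the right side and raise $z$ to $K/\delta$ on the arcs. Finally we add a weight $e^{J\cos\psi}$ at each cell end and let $J\to\infty$. This pins $\psi$ to $2\pi\mathbb Z$ there, so the $q_c$ become integers.

The field $\beta$ now consists of independent Brownian bridges. Integrating them out gives the law (16) with

$$w(n)=e^{-K'n^2/2}\;\mathbb E\exp\Big[K\int_0^1\cos\big(2\pi nx+\beta(x)\big)dx\Big],$$

where the rescaled bridge has action $\frac{K'}2\int_0^1\dot\beta^2$. This $w$ is again bounded, even, positive and independent of $\delta$.

In the stiffened model $-\frac1{2\pi}\int\dot h\psi=Q$. So in the original model

$$
\Big\langle\Big(\frac1{2\pi}\int\dot h\,\psi\Big)^2\Big\rangle\ge c_\Delta . \tag{21}
$$

**The critical point.** For each $R$, the bounds (20) and (21) hold for all $\alpha\in I$ and $|\ell|\le R$ once $\omega_n$ is small enough. The constant $c_\Delta$ does not depend on $R$. Given a low energy sequence, we can therefore choose $R_j\to\infty$ so slowly that the relevant bound holds for all $|\ell|\le R_j$ when $j$ is large.

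Let the physical coupling be $\alpha_0>1$. Construct a limit state with $I=[\alpha_1,\alpha_0]$, $1<\alpha_1<\alpha_0$, and $J_j=[-R_j,0]$. Suppose that $\lambda_1=+1$. By Eq. (4), the quadratic form

$$\Sigma(f)=\alpha\mathcal E(f)-\alpha^2\langle\mathcal E(\psi,f)^2\rangle$$

satisfies $0\le\Sigma\le\alpha\mathcal E$. By Eq. (11),

$$\Sigma(\cos kt)+\Sigma(\sin kt)=\alpha\big(k-\langle|a_k|^2\rangle\big)\to0$$

for every $k$, and hence $\Sigma(h)\to0$. The mass term in $\mathcal A(\psi,h)$ has variance at most $\int m\dot h^2$, which tends to zero because $\ell_j\le0$. So the left side of Eq. (20) tends to zero, a contradiction.

Thus $\lambda_1=-1$, and $\langle|\psi_1|^2\rangle\to0$ at the points $(\alpha_j,\ell_j)$. The physical model $(\alpha_0,0)$ is stiffer, so the same holds for it.

Now let $\alpha_0<1$. Take $I=[\alpha_0,\alpha_1]$, $\alpha_0<\alpha_1<1$, and $J_j=[0,R_j]$. If $\lambda_1=-1$, each $\langle|\psi_k|^2\rangle$ tends to zero while staying below $1/\alpha k$. As $h$ is smooth, this contradicts Eq. (21).

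Thus $\lambda_1=+1$. The physical model is softer, so $\liminf\alpha_0\langle|\psi_1|^2\rangle\ge\alpha_0/\alpha_1$.

Every low energy sequence has a subsequence with these properties, and $\alpha_1$ may be taken arbitrarily close to $\alpha_0$. By Eq. (6) we have proved that, **for all $V>0$ and $M>0$,**

$$
\lim_{\omega_n\to0}\bar G_n=\begin{cases}0,&\alpha>1,\\[2pt]1,&0<\alpha<1.\end{cases} \tag{22}
$$

## 3. Reparametrization Symmetry in Transport of Electrons with Spin

We turn to the model with a charge field $\theta$ and a spin field $\phi$. In the normalization of ref. [6], with the regulator of Eq. (1), its boundary action is

$$
S=\frac{\alpha_\rho}2\mathcal E(\theta)+\frac{\alpha_\sigma}2\mathcal E(\phi)+\int_0^{2\pi}\!dt\,\Big[\frac{m_\rho}2\dot\theta^2+\frac{m_\sigma}2\dot\phi^2-z\cos\theta\cos\phi\Big]. \tag{23}
$$

Here $\alpha_\nu=1/\eta_\nu$, $m_\nu=M_\nu\epsilon$ and $z=V/\epsilon$. The sign of $V$ is immaterial, since $\theta\to\theta+\pi$ reverses it. The two conductances are

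$$G_k^\rho=\alpha_\rho k\langle|\theta_k|^2\rangle,\qquad G^\sigma_k=\alpha_\sigma k\langle|\phi_k|^2\rangle,$$

with averages $\bar G^\nu_n$ as in Eq. (2). In terms of $\phi_\pm=\theta\pm\phi$ the barrier is $\frac z2(\cos\phi_++\cos\phi_-)$. Section 2.1 therefore applies, and $0\le G_k^\nu\le1$.

The argument of Section 2.3 needs $c=1$, so it cannot be used directly for two bulk fields. It does apply when $\alpha_\sigma=0$. The spin field is then a rotor with a purely local action. We now show that in this case $\theta$ is localized for $\alpha_\rho>4$.

Let $e^\ell$ multiply $M_\rho$, $M_\sigma$ and $V$, and reparametrize both fields. The rotor action changes only through $\epsilon$, so this change is part of the third effect in Section 2.2. Eq. (7) thus holds for observables of $\theta$, with only $\mathcal E(\theta)$ on its left side. Eqs. (8) to (13) follow for $\theta$ without change.

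It remains to prove Eq. (20) for $\alpha_\rho\in I\subset(4,\infty)$. Put $\Delta=4/\min I$. We soften $z$ and $\theta$ as in Eq. (19), with $\Delta/4$ and $\kappa/4$ in place of $\Delta$ and $\kappa$.

We also add an independent uniform angle to the rotor in each cell. Only configurations with zero spin charge in every cell then survive. For these, the Cauchy-Schwarz inequality bounds the rotor variance by that of independent Brownian motions on the cells, as in the last term of Eq. (19). We soften the rotor to these Brownian motions.

The $\theta$ charge $q_c$ of a cell now has a weight $\tilde w(q_c)$ that is even, bounded and independent of $\delta$. It is a sum of positive terms over configurations of particles $(\pm1,\pm1)$ with total charge $(q_c,0)$. Such configurations exist exactly when $q_c$ is even.

Writing $q_c=2n_c$, we obtain the gas (16) for the $n_c$, with $w(n)=\tilde w(2n)$. Eq. (20) follows, and the last part of Section 2.5 gives

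$$
\lim_{\omega_n\to0}\bar G^\rho_n=0\qquad\text{for }\alpha_\sigma=0,\ \alpha_\rho>4 . \tag{24}
$$

## 4. Phase Diagram at Arbitrary Strength of the Periodic Potential

Four comparisons reduce the model (23) to Eqs. (22) and (24). In each of them $G_k$ denotes the conductance of the spinless model that results.

*Removing one scattering term.* Drop $\cos\phi_-$ from the barrier. With $\mu=\min_\nu m_\nu/\alpha_\nu$, the Gaussian variance of $\phi_{+,k}$ is

$$\sum_\nu\frac1{\alpha_\nu|k|+2\pi m_\nu k^2}\le\frac{\eta_\rho+\eta_\sigma}{|k|+2\pi\mu k^2}.$$

A further softening thus turns $\phi_+$ into a spinless field with $\alpha=1/(\eta_\rho+\eta_\sigma)$. The same can be done for $\phi_-$. Since $|\theta_k|^2+|\phi_k|^2=\frac12(|\phi_{+,k}|^2+|\phi_{-,k}|^2)$,

$$
\eta_\rho G^\rho_k+\eta_\sigma G^\sigma_k\le(\eta_\rho+\eta_\sigma)\,G_k . \tag{25}
$$

*Freezing one spin species.* Stiffen the model by imposing $\theta_k=\phi_k$ for $k\ne0$. The zero modes of $\phi_\pm$ are independent uniform angles, so $\cos\phi_-$ decouples. The field $\phi_+$ is spinless with $\alpha=(\alpha_\rho+\alpha_\sigma)/4$.

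We apply the comparison principle to the real and imaginary parts of $\alpha_\rho\theta_k+\alpha_\sigma\phi_k$, which becomes $2\alpha\,\phi_{+,k}$. In the original model the cross term in its variance vanishes by the symmetry $\phi\to-\phi$. Hence

$$
\alpha_\rho G^\rho_k+\alpha_\sigma G^\sigma_k\ge(\alpha_\rho+\alpha_\sigma)\,G_k . \tag{26}
$$

*Removing the spin bath.* Setting $\alpha_\sigma=0$ is a softening. So $G^\rho_k$ is at most its value in the rotor model of Eq. (24).

*Freezing the spin field.* Imposing $\phi_k=0$ for $k\neq0$ and pinning $\phi_0$ to zero is a stiffening. So $G_k^\rho\ge G_k$, with $\alpha=\alpha_\rho$.

The last two comparisons also hold with charge and spin exchanged. Combining them all with Eqs. (22) and (24), we arrive at the main result. **For all $V\neq0$ and $M_\rho,M_\sigma>0$, in the low energy limit,**

$$
\begin{aligned}
\eta_\rho+\eta_\sigma<1\ &\Longrightarrow\ \bar G^\rho_n\to0\ \text{ and }\ \bar G^\sigma_n\to0,\\
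1/\eta_\rho+1/\eta_\sigma<4\ &\Longrightarrow\ \bar G^\rho_n\to1\ \text{ and }\ \bar G^\sigma_n\to1,\\
\eta_\nu<1/4\ &\Longrightarrow\ \bar G^\nu_n\to0\qquad(\nu=\rho,\sigma),\\
\eta_\nu>1\ &\Longrightarrow\ \bar G^\nu_n\to1\qquad(\nu=\rho,\sigma).
\end{aligned} \tag{27}
$$

This has four consequences for the phase diagram.

1. A spin rotation invariant wire has $\eta_\sigma=1/2$. For every barrier it is an insulator when $\eta_\rho<1/2$ and a perfect conductor when $\eta_\rho>1/2$.
2. For $\eta_\rho<1/4$ and $\eta_\sigma>1$, every barrier blocks charge and transmits spin perfectly. The mirror region has the opposite behavior.
3. Every point not covered by the first two lines of Eq. (27) satisfies
$$1\le\eta_\rho+\eta_\sigma\le1+(\eta_\rho-\eta_\sigma)^2 .$$
For every barrier, the boundary between insulator and conductor is therefore pinched at $(\frac12,\frac12)$ and is tangent there to the line $\eta_\rho+\eta_\sigma=1$.
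4. By the comparison principle, each $G_k^\nu$ is nonincreasing in $|V|$ for all $\eta_\rho,\eta_\sigma$. A blocked channel cannot reopen as the barrier is raised.

## 5. Discussions and Conclusions

Ref. [6] divides the plane into a region I, $\eta_\rho+\eta_\sigma<1$, where the barrier grows at one loop, and a region II where it decays. Eq. (27) proves that all of region I is insulating at any barrier strength. It also shows that region II contains at least three phases. At $(\eta_\rho,\eta_\sigma)=(\frac15,2)$, for example, an arbitrarily weak barrier blocks the charge. The cause is the composite operator $\cos2\theta$, which appears as the charge two in Section 3. Its role was predicted in refs. [4,5], and ref. [6] anticipated that composite operators could enrich the diagram.

Ref. [6] also contrasts its line with the line $\eta_\rho+\eta_\sigma=2$ of refs. [4,5]. The difference is one of normalization. Eq. (1) comes from a field on a half line, whereas a wire that extends on both sides of the barrier contributes $\mathcal E$ twice. The Luttinger parameters of such a wire are $K_\nu=2\eta_\nu$. The four conditions in Eq. (27) then read

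$$K_\rho+K_\sigma<2,\qquad K_\rho^{-1}+K_\sigma^{-1}<2,\qquad K_\nu<\tfrac12,\qquad K_\nu>2,$$

and their boundaries are the weak and strong barrier lines of refs. [4,5].

For the resistively shunted Josephson junction, $MV$ is proportional to the ratio of the Josephson and charging energies, and $G$ is the mobility of the phase. When the phases are defined by the mobility, Eq. (22) excludes the bending of the transition line reported in refs. [10,11]. It confirms the conclusion of refs. [12,13].

Eq. (12) can be checked against known results. On the critical line $\alpha=1$, the boundary states of ref. [17] have $\lambda_2=(3\lambda_1^2-1)/2$. The covariance in Eq. (12) is then $2G(1-G)$, so the series (9) diverges logarithmically with this coefficient. This agrees with the flow $dG/d\ln(1/T)=-2(\alpha-1)\,G(1-G)$ found for weakly interacting electrons in ref. [19].

We close with what has not been proved. Our statements concern conductances at imaginary frequency with the regulator of Eq. (1), and they give no rate of convergence. Between the line $\eta_\rho+\eta_\sigma=1$ and the hyperbola $1/\eta_\rho+1/\eta_\sigma=4$, Eq. (27) determines both conductances only in the mixed phases. If just one of the $\eta_\nu$ lies outside $[\frac14,1]$, it determines only the conductance of that channel. If both lie inside, it determines neither. In that last region the phase is expected to depend on $V$ through an unstable fixed point [4,7], and its description would require an analogue of Section 2.3 at $c=2$.

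## References

[1] A. A. Belavin, A. M. Polyakov and A. B. Zamolodchikov, Nucl. Phys. B **241**, 333 (1984); J. L. Cardy, Nucl. Phys. B **240**, 514 (1984).

[2] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[3] J. Fröhlich and Y. M. Park, Commun. Math. Phys. **59**, 235 (1978).

[4] C. L. Kane and M. P. A. Fisher, Phys. Rev. B **46**, 15233 (1992).

[5] A. Furusaki and N. Nagaosa, Phys. Rev. B **47**, 4631 (1993).

[6] T. Lee, *U(1) Chiral Symmetry in One-Dimensional Interacting Electron System with Spin*, arXiv:1510.01054.

[7] Y. Hamamoto, K.-I. Imura and T. Kato, arXiv:0710.3474.

[8] A. Schmid, Phys. Rev. Lett. **51**, 1506 (1983); S. A. Bulgadaev, *Phase diagram of a dissipative quantum system*, JETP Lett. **39** (1984).

[9] P. Fendley, A. W. W. Ludwig and H. Saleur, Phys. Rev. Lett. **74**, 3005 (1995).

[10] K. Masuki, H. Sudo, M. Oshikawa and Y. Ashida, Phys. Rev. Lett. **129**, 087001 (2022).

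[11] R. Daviet and N. Dupuis, Phys. Rev. B **108**, 184514 (2023).

[12] N. Paris, L. Giacomelli, R. Daviet, C. Ciuti, N. Dupuis and C. Mora, Phys. Rev. B **111**, 064509 (2025).

[13] N. Paris, O. Bouverot-Dupuis and C. Mora, arXiv:2611.14637.

[14] K. H. Kjaer and H. J. Hilhorst, J. Stat. Phys. **28**, 621 (1982).

[15] J. Fröhlich and B. Zegarlinski, J. Stat. Phys. **63**, 455 (1991).

[16] C. Garban, arXiv:2312.04536.

[17] C. G. Callan, I. R. Klebanov, A. W. W. Ludwig and J. M. Maldacena, Nucl. Phys. B **422**, 417 (1994); J. Polchinski and L. Thorlacius, Phys. Rev. D **50**, R622 (1994).

[18] M. R. Gaberdiel and A. Recknagel, JHEP **11**, 016 (2001); R. A. Janik, Nucl. Phys. B **618**, 675 (2001).

[19] K. A. Matveev, D. Yue and L. I. Glazman, Phys. Rev. Lett. **71**, 3351 (1993).

[20] S. Fredenhagen, M. R. Gaberdiel and C. A. Keller, J. Phys. A **40**, F17 (2007).

[21] F. J. Dyson, Commun. Math. Phys. **12**, 91 (1969).

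[22] I. B. Frenkel and V. G. Kac, Invent. Math. **62**, 23 (1980); G. Segal, Commun. Math. Phys. **80**, 301 (1981).
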